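\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\G}{\mathfrak G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\sP}{\mathsf P}
\newcommand{\T}{^{\mathsf T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\KL}{KL}
\title{Overlap structure of Potts and $O(D)$ spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the mean-field Potts, XY and Heisenberg spin glasses are
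asymptotically ultrametric and synchronized at every positive temperature
and in every external field, with no perturbation of the Hamiltonian. Once
each replica is moved by a suitable global symmetry, the overlap matrices
are positive semidefinite, and in every triple of replicas two of them
coincide and are dominated by the third. We derive this from identities of
Ghirlanda--Guerra type with several reference replicas. For symmetric models
whose self-overlap is asymptotically isotropic, such as the Potts glass
with a sufficiently antiferromagnetic mean coupling, we also show that the
full overlap array converges. The limit is a scalar Ruelle probability
cascade multiplied by independent Haar-distributed symmetries.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Spin glasses with more than two spin values were introduced soon after the
Sherrington--Kirkpatrick (SK) model. In the Potts glass \cite{ES,GKS} each
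site carries one of $D$ colors. In the $O(D)$ spin glass \cite{AJKT,GT} it
carries a unit vector, and the cases $D=2,3$ are the XY and Heisenberg
models. Independent Gaussian couplings reward or penalize agreement between
each pair of spins. The overlap of two configurations is a $D\times D$
matrix.

Parisi's ansatz \cite{MPV} makes two predictions for these models. The first
is a variational formula for the free energy, whose order parameter is an
increasing path of positive semidefinite matrices. The second concerns
independent samples from the Gibbs measure. Up to global symmetries, their
overlap matrices should be positive semidefinite and ordered, and they
should be arranged on a tree.

The first prediction was proved by Panchenko \cite{PanPotts,PanVec}; see
\cite{CM,CHI} for extensions. At low temperature, the second has to our
knowledge been available only for modified models, to which a perturbation
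or a generic mixture of interactions is added \cite{PanPotts,PanVec,BS}.
For Ising spins, Aronow and Lopatto \cite{AL} recently removed the need for
such a modification. Here we do so for the Potts and $O(D)$ spin glasses.
The hierarchical structure is proved at all temperatures and fields. The
law of the overlap array is identified when the self-overlap is isotropic.

\subsection{Model and limiting objects}
Fix $D\ge2$ and $\beta>0$. We treat two spin spaces $\Sigma\subset\R^D$,
each with a symmetry group $\G$.
\begin{itemize}
\item \emph{Potts:} $\Sigma$ is the standard basis, and $\G$ consists of
the permutation matrices.
\item \emph{$O(D)$:} $\Sigma$ is the unit sphere, and $\G=O(D)$.
\end{itemize}
Let $P_1$ be the uniform measure on $\Sigma$. For $\sigma,\tau\in\Sigma^N$
and independent standard Gaussian variables $(g_{ij})$, put
\[
 H_N(\sigma)=\frac\beta{\sqrt N}\sum_{i,j\le N}g_{ij}\,\sigma_i\cdot\sigma_j,
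 \qquad R(\sigma,\tau)=\frac1N\sum_{i\le N}\sigma_i\tau_i\T,
 \qquad \mu_\sigma=\frac1N\sum_{i\le N}\delta_{\sigma_i}.
\]
The Gibbs measure is
\begin{equation}\label{eq:gibbs}
 G_N(d\sigma)=Z_N^{-1}\exp\bigl(H_N(\sigma)+NV(\mu_\sigma)\bigr)
 P_1^{\otimes N}(d\sigma),
\end{equation}
where $V$ is any measurable function with
\begin{equation}\label{eq:V}
 |V(\mu)-V(\mu')|\le C_V\|\mu-\mu'\|_{\rm TV}.
\end{equation}
The standard models have $V=0$. Other choices give external fields,
single-site anisotropies, and ferromagnetic or antiferromagnetic mean
couplings.

Let $\sigma^1,\sigma^2,\ldots$ be independent samples from $G_N$, called
replicas, and write $\langle\cdot\rangle$ for the average over them. Set
$R_{ll'}=R(\sigma^l,\sigma^{l'})$. A \emph{limiting array} is a
subsequential limit in law of $(R_{ll'})_{l,l'\ge1}$ under
$\E\langle\cdot\rangle$. Its finite block matrices are positive
semidefinite. We write $\|R\|$ for the Frobenius norm, $\preceq$ for the
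positive semidefinite order, and $\sP(R)=(RR\T)^{1/2}$. A function of a
tuple of matrices $(r_l)$ is \emph{invariant} if it is unchanged under
$(r_l)\mapsto(r_lg)$ for every $g\in\G$.

\subsection{Identities, hierarchy, and full array}
Our first result states that, relative to any finite set of reference
replicas, the remaining replicas follow a P\'olya urn rule \cite{BMQ} up to
symmetry. For a single reference replica this has the form of the
Ghirlanda--Guerra identities \cite{GG}, with a base measure that may be
random.

\begin{theorem}\label{thm:urn}
Every limiting array can be realized jointly with random probability
measures $\Lambda_J$, indexed by the nonempty finite sets
$J\subset\mathbb N$, with the following properties. Let $\cF_J$ be generated
by $(R_{ll'})_{l,l'\in J}$ and $(\Lambda_I)_{I\subset J}$. For $j\notin J$,
the conditional law of $(R_{lj})_{l\in J}$ given $\cF_J$ is $\Lambda_J$.
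Almost surely, for all $\emptyset\ne I\subset J$ and all bounded invariant
Borel functions $\varphi$ of $(r_l)_{l\in I}$,
\begin{equation}\label{eq:urn}
 |J|\,\Lambda_J(\varphi)=|I|\,\Lambda_I(\varphi)
 +\sum_{j\in J\setminus I}\varphi\bigl((R_{lj})_{l\in I}\bigr).
\end{equation}
\end{theorem}

The main theorem gives ultrametricity and synchronization.

\begin{theorem}\label{thm:tree}
Let $\beta>0$ and let $V$ satisfy \eqref{eq:V}. For every limiting array,
almost surely there exist $g_1,g_2,\ldots\in\G$ such that the matrices
\[
 P_{ll'}=g_l\T R_{ll'}g_{l'},\qquad l\ne l',
\]
are symmetric and positive semidefinite, and any three distinct labels can
be named $l,l',j$ so that
\[
 P_{lj}=P_{l'j}\preceq P_{ll'}.
\]
\end{theorem}

The usual scalar overlap for these models is
$q_{ll'}=\max_{g\in\G}\tr(R_{ll'}g)$.

\begin{corollary}\label{cor:um}
For every $\delta>0$,
\[
 \lim_{N\to\infty}\E\bigl\langle
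 \one\{q_{12}\le\min(q_{13},q_{23})-\delta\}\bigr\rangle=0.
\]
The same holds with $q_{ll'}$ replaced by the $c$th largest singular value
of $R_{ll'}$, for each $c\le D$.
\end{corollary}

To describe the law of the array, let $m=\int\sigma\,P_1(d\sigma)$ and let
$\Pi$ be the orthogonal projection onto the span of $\Sigma-m$. Thus $m=0$
and $\Pi=\mathrm{Id}$ in the $O(D)$ case. In the Potts case $m=\one/D$ and
$\Pi$ projects onto $\one^\perp$. For a probability measure $\zeta$ on
$[0,1]$, the Ruelle probability cascade (RPC) array $(u_{ll'})_{l\ne l'}$
with marginal $\zeta$ is the exchangeable ultrametric array such that the
conditional law of $u_{1,n+1}$ given $(u_{ll'})_{l,l'\le n}$ is
\begin{equation}\label{eq:gg}
 \frac1n\zeta+\frac1n\sum_{l=2}^n\delta_{u_{1l}},\qquad n\ge1.
\end{equation}
Such an array exists and its law is unique; see \cite{Ruelle,BR} and
\cite[Section~2.4]{PanBook}.

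\begin{theorem}\label{thm:array}
There is a probability measure $\zeta$ on $[0,1]$, depending only on
$\Sigma$ and $\beta$, with the following property. Let
$V(\mu_\sigma)=U(R(\sigma,\sigma))$, where $U$ is Lipschitz and
$U(gMg\T)=U(M)$ for $g\in\G$. Suppose that
\begin{equation}\label{eq:iso}
 \lim_{N\to\infty}\E\langle\|R_{11}-\mathrm{Id}/D\|\rangle=0.
\end{equation}
Then, along the full sequence,
\begin{equation}\label{eq:limit}
 (R_{ll'})_{l\ne l'}\ \Longrightarrow\
 \Bigl(mm\T+\frac{u_{ll'}}{\tr\Pi}\,g_l\Pi g_{l'}\T\Bigr)_{l\ne l'},
\end{equation}
where $u$ is the RPC array with marginal $\zeta$ and the $g_l$ are
independent Haar-distributed elements of $\G$, independent of $u$.
Condition \eqref{eq:iso} holds at every temperature if $U(M)=-K\|M\|^2$
with $K\ge\beta^2/2$.
\end{theorem}

For Potts spins the last choice of $U$ adds the mean coupling
$-(K/N)\sum_{i,j}\one\{\sigma_i=\sigma_j\}$. The theorem then confirms the
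scalar order parameter predicted in \cite{ES,GKS} for the Gibbs measure
itself. Bates and Sohn \cite{BS} and Chen \cite{ChenPotts} proved the
corresponding reduction of the free energy formula. The moments that
determine $\zeta$ are given in \eqref{eq:moments}.

We do not prove \eqref{eq:iso} for $V=0$. In the Potts case with many colors
it is false at some temperatures \cite{Mourrat}. So for $V=0$,
Theorems~\ref{thm:urn} and~\ref{thm:tree} are unconditional, while
Theorem~\ref{thm:array} is conditional on \eqref{eq:iso}.

\subsection{Proof ideas}
\subsubsection{Previous approaches}
Panchenko derived ultrametricity from the full Ghirlanda--Guerra identities
by duplicating replicas and comparing barycenters \cite{PanUM}. He then used
matrix versions of the identities to synchronize overlaps
\cite{PanPotts,PanVec}. The perturbation that supplies these identities
breaks the symmetry $\G$, so it does change the overlap array. Engler and Ko
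\cite{EK} obtain synchronization for multi-species models from a cascade
enrichment instead.

Aronow and Lopatto \cite{AL} extract the identities from the original
couplings. They first show that the law of the local fields of two replicas,
given all overlaps, depends only on the overlap of those two replicas. They
then integrate by parts against a test function that forces a local field to
be large. The magnetization of a new replica becomes the sign of a linear
function of its overlaps, which yields identities for nonlinear functions;
see in particular \cite[Sections~6 and~9.3]{AL}. Their first step uses a
Guerra bound along the Parisi path. A scalar path passes through every
overlap value, but a matrix path misses most matrices, so that step does not
carry over.

\subsubsection{Ideas of the present proof}
We keep the scheme of \cite{AL}, in which a quantity determined by the
reference replicas is computed by integration by parts and large fields are
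used to create nonlinear test functions. We make three changes.

First, we replace the Guerra bound by the elementary fact that the couplings
are strongly log-concave given the replicas. Conditioning on further replicas
then has almost no effect on a normalized linear function of the couplings.
This gives \eqref{eq:urn} for the products $a_w\cdot a_{w'}$, where
$a_w=N^{-1}\sum_iw_i\tau_i$ is the response of a new replica $\tau$ to a
vector $w\in\R^N$.

Second, we iterate the large-field argument. At a site where the field
generated by $w$ is large, $\tau_i$ nearly maximizes $\tau_i\cdot a_w$. We
use the set of these sites as a new vector $w'$ and repeat. The responses
then span a space closed under maximization over $\Sigma$. We show, for the
sphere and the simplex separately, that their scalar products determine all
invariant functions.

Third, \eqref{eq:urn} with several references lets us duplicate a replica
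exactly, up to an element of $\G$. A matrix version of Panchenko's barycenter
argument then produces the symmetries $g_l$, the tree and the ordering.

\subsubsection{Outline of the proof}
Section~\ref{sec:cond} proves the two estimates at finite $N$.
Section~\ref{sec:ident} derives Theorem~\ref{thm:urn} from them, and
Section~\ref{sec:geom} proves Theorem~\ref{thm:tree}.
Section~\ref{sec:law} proves Theorem~\ref{thm:array}. Only that section uses
the Parisi formula.

\section{Conditioning on the replicas}\label{sec:cond}
This section describes the couplings given finitely many replicas.
Section~\ref{sub:probes} constructs the vectors $w$, and
Section~\ref{sub:ibp} proves the identity for products of responses.
Section~\ref{sub:large} computes the response at sites with a large field.
Constants $C,c>0$ never depend on $N$.

\subsection{The conditional law of the couplings}
The diagonal terms of $H_N$ do not depend on $\sigma$. Dropping them, we may
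write
\[
 H_N(\sigma)=\frac\beta{\sqrt N}\sum_{i<j}(A_{ij}+B_{ij})\,\sigma_i\cdot\sigma_j,
\]
where $A$ and $B$ are independent symmetric matrices with zero diagonal and
independent standard Gaussian entries above it. For use in
Section~\ref{sec:law}, fix $p\ge2$ and define, with new independent standard
Gaussian coefficients,
\[
 H_{N,p}(\sigma)=N^{-(2p-1)/2}\sum_{i_1,\ldots,i_{2p}\ \text{distinct}}
 g_{i_1\cdots i_{2p}}\prod_{r=1}^p\sigma_{i_{2r-1}}\cdot\sigma_{i_{2r}}.
\]
Its covariance is $N\|R(\sigma,\tau)\|^{2p}+O(1)$. We prove
Theorems~\ref{thm:urn} and~\ref{thm:tree} for the more general Hamiltonians
\begin{equation}\label{eq:general}
 H_N(\sigma)+\sqrt{\epsilon_N}\,H_{N,p}(\sigma)+NV_N(\mu_\sigma),
 \qquad 0\le\epsilon_N\le1,
\end{equation}
where the $V_N$ satisfy \eqref{eq:V} with a common constant.

Collect all Gaussian coefficients in a vector $\mathbf g$, and write the
Gaussian part of \eqref{eq:general} as $\mathbf g\cdot\Phi(\sigma)$. Given
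$\sigma^1,\ldots,\sigma^n$, the density of $\mathbf g$ is proportional to
\begin{equation}\label{eq:posterior}
 \exp\bigl(-|\mathbf g|^2/2+\Psi(\mathbf g)\bigr),\qquad
 \Psi(\mathbf g)=\sum_{l\le n}\mathbf g\cdot\Phi(\sigma^l)-n\log Z_N(\mathbf g).
\end{equation}
The function $\Psi$ is concave, and it remains so when some coordinates are
fixed. Under any density of this form with concave $\Psi$, a $1$-Lipschitz
function has variance at most one \cite{BL}. It also deviates from its mean
by more than $t$ with probability at most $2e^{-t^2/2}$
\cite[Chapter~5]{BGL}.

\subsection{Probes and responses}\label{sub:probes}
Fix $k\ge1$ and call $\sigma^1,\ldots,\sigma^k$ the reference replicas. Choose
disjoint deterministic sets of sites $\cB_0,\cB_1,\ldots$ with
$|\cB_\ell|=\lfloor2^{-\ell-1}N\rfloor$. Let $\cW_0$ be the rational span of
the \emph{basic probes}
\[
 w_i=\sigma_i^l(c)\one\{i\in\cB_0\},\qquad l\le k,\quad c\le D,
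\]
where $\sigma^l_i(c)$ is the $c$th coordinate of $\sigma_i^l$. For
$w\in\cW_{\ell-1}$ and an integer $L\ge1$, put
\[
 y_i(w)=\frac1{\sqrt N}\sum_jA_{ij}w_j,\qquad
 f_L(y)=\min\{1,(y-L)_+\},\qquad
 (T_{\ell,L}w)_i=f_L(y_i(w))\one\{i\in\cB_\ell\}.
\]
Let $\cW_\ell$ be the rational span of $\cW_{\ell-1}$ and these vectors. We
regard $\cW=\bigcup_\ell\cW_\ell$ as a countable set of formal expressions,
called \emph{probes}, that can be evaluated at every $N$. The entries of
each probe are bounded uniformly in $N$. A probe in $\cW_\ell$ is supported
on $\cB_0\cup\cdots\cup\cB_\ell$. It depends only on the reference spins and
the entries of $A$ within this union.

For a configuration $\tau$, define
\[
 a_w(\tau)=\frac1N\sum_iw_i\tau_i\in\R^D,\qquad
 m_w=\frac1N\sum_iw_i,\qquad v_w=\frac1N\sum_iw_i^2,
\]
and
\[
 \theta=(m_w,v_w)_{w\in\cW},\qquad
 X(\tau)=\bigl((a_w(\tau))_{w\in\cW},\,(R(\sigma^l,\tau))_{l\le k}\bigr).
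\]
These take values in fixed compact product spaces. We write
$x=((a_w),(r_l))$ for a possible value of $X$. For a finite set $J$ of
labels, let $\cG_J$ be generated by $A$ and $(\sigma^l)_{l\in J}$, and put
$\cG_n=\cG_{\{1,\ldots,n\}}$. All probes are $\cG_k$-measurable.

\subsection{Products of responses}\label{sub:ibp}
\begin{lemma}\label{lem:ibp}
For probes $w,w'$, put $\phi(\tau)=a_w(\tau)\cdot a_{w'}(\tau)$ and
$O_{w,w'}=N^{-3/2}\,w\cdot Bw'$. For every $n\ge k$,
\[
 O_{w,w'}-\beta\Bigl(\sum_{l\le n}\phi(\sigma^l)
 -n\E[\phi(\sigma^{n+1})\mid\cG_n]\Bigr)\longrightarrow0\quad\text{in }L^2.
\]
\end{lemma}
\begin{proof}
Given $\cG_n$, the variable $O_{w,w'}$ is linear in $B$, and its coefficient
vector has norm at most $C/\sqrt N$. By \eqref{eq:posterior}, its conditional
variance is at most $C/N$. Integration by parts in \eqref{eq:posterior}
gives, for $i\ne j$,
\[
 \E[B_{ij}\mid\cG_n]=\frac\beta{\sqrt N}\Bigl(\sum_{l\le n}
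 \sigma_i^l\cdot\sigma_j^l-n\E[\sigma_i^{n+1}\cdot\sigma_j^{n+1}\mid\cG_n]\Bigr).
\]
Multiply by $N^{-3/2}w_iw'_j$ and sum. The omitted terms $i=j$ contribute
$O(1/N)$.
\end{proof}

\subsection{Sites with a large field}\label{sub:large}
Let $s(a)=\max_{\sigma\in\Sigma}\sigma\cdot a$. Given constants $(C_w)$, call
a pair $(\theta,x)$ \emph{admissible} if the following hold.
\begin{enumerate}[label=(A\arabic*)]
\item The map $w\mapsto a_w$ is $\mathbb Q$-linear and $|a_w|^2\le v_w$. For
the basic probe with indices $(l,c)$, the vector $2a_w$ is the $c$th row of
$r_l$. In the Potts case, the coordinates of $a_w$ sum to $m_w$.
\item If $w'=T_{\ell,L}w$, then $m_{w'}>0$ whenever $v_w>0$, and
\[
 a_{w'}\in m_{w'}\conv\Sigma,\qquad
 m_{w'}s(a_w)-a_w\cdot a_{w'}\le C_wm_{w'}/L.
\]
\end{enumerate}

\begin{lemma}\label{lem:large}
There are constants $C_w$, independent of $L$, such that every subsequential
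limit in law of $(\theta,X(\sigma^{k+1}))$ is almost surely admissible.
\end{lemma}
\begin{proof}
Write $\tau=\sigma^{k+1}$. The joint law of the replicas is invariant under
permutations of the sites. Hence the average of $\sigma_i^l\tau_i\T$ over
$\cB_0$ differs from $R(\sigma^l,\tau)$ by $O(N^{-1/2})$ in $L^2$. The other
parts of (A1), and the inclusion in (A2), hold for every $N$.

Fix $w\in\cW_{\ell-1}$, $w'=T_{\ell,L}w$ and $i\in\cB_\ell$. Abbreviate
$a=a_w(\tau)$, $v=v_w$ and $y=y_i(w)$. Let $\gamma$ be the vector of Gaussian
coefficients whose indices include $i$. Since $w$ involves only earlier
blocks, $w$ and $a$ depend neither on $\gamma$ nor on $\tau_i$.

\emph{1. The local field.}
The Gaussian part of the Hamiltonian at $\tau$ equals $\tau_i\cdot h$ plus
terms free of $\tau_i$. The coordinates of $h\in\R^D$ are
$h^c=\gamma\cdot\psi^c$, where $\psi^c$ depends only on $(\tau_j)_{j\ne i}$
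and $|\psi^c|\le C$. Also $y=\gamma\cdot e$ for a vector $e$ with $|e|^2=v$
and $e\cdot\psi^c=\beta a^c$. So when $v>0$,
\begin{equation}\label{eq:split}
 h=\frac{\beta y}v\,a+h^\perp,
\end{equation}
where the coordinates of $h^\perp$ are scalar products of $\gamma$ with
bounded vectors orthogonal to $e$.

Let $\mathcal H$ be generated by the $k+1$ replicas and the Gaussian
coefficients outside $\gamma$. Given $\mathcal H$, the density of $\gamma$
has the form \eqref{eq:posterior} with $|\nabla_\gamma\Psi|\le C$, because
$|\nabla_\gamma(\mathbf g\cdot\Phi(\sigma))|\le C$ for every $\sigma$. For an
$\mathcal H$-measurable unit vector $e'\perp e$, integration by parts gives
\[
 \E[(\gamma\cdot e')^2\mid\mathcal H,y]
 \le1+C\,\E[(\gamma\cdot e')^2\mid\mathcal H,y]^{1/2}.
\]
Therefore
\begin{equation}\label{eq:perp}
 \E[\,|h^\perp|\mid\mathcal H,y]\le C.
\end{equation}
By the same gradient bound, the conditional density of $z=y/\sqrt v$ lies
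between constant multiples of $e^{-z^2/2-C|z|}$ and $e^{-z^2/2+C|z|}$. Thus
\begin{equation}\label{eq:mass}
 \E[f_L(y)\mid\mathcal H]\ge\pi_L(v),
\end{equation}
where $\pi_L$ is deterministic, continuous on $[0,\infty)$ and positive on
$(0,\infty)$.

\emph{2. The spin.}
Condition on everything except $\tau_i$. By \eqref{eq:V}, the density of
$\tau_i$ with respect to $P_1$ is within constant factors of the normalized
weight $e^{\tau_i\cdot h}$. Put $\Delta(\sigma)=s(h)-\sigma\cdot h\ge0$. On
both spin spaces,
\[
 P_1(\Delta\le t)\le Ct^DP_1(\Delta\le1)\qquad(t\ge1),
\]
uniformly in $h$. For the simplex this holds because
$P_1(\Delta\le1)\ge1/D$. For the sphere, $P_1(\Delta\le t)$ is comparable to
$\min(1,t/|h|)^{(D-1)/2}$. It follows that the conditional mean of
$\Delta(\tau_i)$ is at most $C$. On $\{y\ge L\}$, \eqref{eq:split} gives
\begin{equation}\label{eq:gap}
 s(a)-\tau_i\cdot a\le\frac v{\beta L}\bigl(\Delta(\tau_i)+2|h^\perp|\bigr).
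\end{equation}

\emph{3. Averaging over the block.}
Let $F$ be a nonnegative Lipschitz function of $(a,v,a_{w'}(\tau),m_{w'})$.
Let $F_i$ be obtained by deleting the $i$th terms from the sums $a_{w'}$ and
$m_{w'}$. Then $|F-F_i|\le C/N$, and $F_i$ depends neither on $\gamma$ nor on
$\tau_i$. By \eqref{eq:perp}--\eqref{eq:gap} and Step~2,
\[
 \E[F_if_L(y)(s(a)-\tau_i\cdot a)]\le\frac{C_w}L\E[F_if_L(y)],\qquad
 \E[F_if_L(y)]\ge\E[F_i\pi_L(v)].
\]
Sum over $i\in\cB_\ell$, divide by $N$, and pass to the limit. Since $F$ is
arbitrary, the limit satisfies the inequality in (A2) and
$m_{w'}\ge2^{-\ell-1}\pi_L(v_w)$ almost surely.
\end{proof}

\section{The overlap identities}\label{sec:ident}
We now prove Theorem~\ref{thm:urn}. Section~\ref{sub:det} gives the
deterministic lemma that passes from products of responses to all invariant
functions. Section~\ref{sub:urn} combines it with the estimates above.

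\subsection{Products of responses determine invariant functions}\label{sub:det}
\begin{lemma}\label{lem:det}
Fix $\theta$. Let $\eta$ be a finite signed measure of total mass zero on
the set of $x$ for which $(\theta,x)$ is admissible. If
$\int a_w\cdot a_{w'}\,d\eta=0$ for all probes $w,w'$, then
$\int\varphi\,d\eta=0$ for every continuous invariant function $\varphi$ of
$(r_l)_{l\le k}$.
\end{lemma}
\begin{proof}
Let $\cA$ be the closed linear span of the functions $\Pi a_w$ in
$L^2(|\eta|;\R^D)$. Pointwise statements below hold $|\eta|$-almost
everywhere. By (A1), $a_w-\Pi a_w$ is constant in $x$. Since $\eta$ has total
mass zero,
\begin{equation}\label{eq:annih}
 \int a\cdot a'\,d\eta=0\qquad(a,a'\in\cA).
\end{equation}
Let $E$ be the set where some $\Pi a_w$ is nonzero. Every element of $\cA$
vanishes off $E$, and $(r_l)$ is constant off $E$. Call a bounded function
$\varphi$ a \emph{multiplier} if $\varphi\cA\subset\cA$. Multipliers form an
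algebra closed under bounded pointwise limits.

We will show that every continuous invariant $\varphi$ is a multiplier, and
that some $b\in\cA$ has $\one_E|b|^{-2}$ as a multiplier, with $b\ne0$ on
$E$. Then \eqref{eq:annih}, applied to $\varphi\one_E|b|^{-2}b$ and $b$,
gives $\int_E\varphi\,d\eta=0$. Taking $\varphi=1$ shows that
$\eta(E^c)=0$, and the lemma follows.

\emph{1. Maximization.}
We claim that
\begin{equation}\label{eq:max}
 \text{for every }a\in\cA\text{ there is }b\in\cA\text{ with }
 b\in\Pi(\conv\Sigma)\text{ and }b\cdot a=s(a).
\end{equation}
First let $a=\Pi a_w$. If $v_w=0$, then $a=0$ and we take $b=0$. Otherwise
choose $\ell$ with $w\in\cW_{\ell-1}$ and set $b_L=\Pi a_{w'}/m_{w'}$, where
$w'=T_{\ell,L}w$. By (A1) and (A2), $b_L$ takes values in $\Pi(\conv\Sigma)$
and $b_L\cdot a\ge s(a)-C_w/L$. Any weak limit $b$ of $(b_L)$ has the
required properties. The functions $\Pi a_w$ are dense in $\cA$, so a second
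weak limit proves \eqref{eq:max}.

Let $a_0\in\cA$ be a uniformly convergent linear combination of all the
$\Pi a_w$ with independent continuously distributed coefficients. By Fubini's
theorem we may fix the coefficients so that $a_0\ne0$ on $E$. We may also
arrange that $a_0^c\ne a_0^{c'}$ wherever $a_w^c\ne a_w^{c'}$ for some $w$.

\emph{2. The sphere.}
Call $a\in\cA$ \emph{full} if it is bounded and nonzero on $E$. For bounded
$a\in\cA$, the element $a+ta_0$ is full for all but countably many $t$.

Let $a$ be full. By \eqref{eq:max}, $e=\one_Ea/|a|$ belongs to $\cA$. For all
but countably many $t>0$ the element $a-te$ is full, so
$\operatorname{sgn}(|a|-t)e\in\cA$ and hence $\one\{|a|>t\}e\in\cA$.
Integrating against $3t^2\,dt$ gives $|a|^2a\in\cA$. By approximation this
holds for all bounded $a\in\cA$. Replacing $a$ by $a+tb$ and taking the
coefficient of $t$ gives
\[
 S_ab:=|a|^2b+2(a\cdot b)a\in\cA\qquad\text{for bounded }a,b\in\cA.
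\]
For full $a$, a direct calculation gives
\[
 |a|^2b=\tfrac13S_a(4b-S_eb).
\]
So $|a|^2$ is a multiplier, first for full $a$ and then for all bounded
$a\in\cA$. By polarization, so is $a_w\cdot a_{w'}$. A continuous
$O(D)$-invariant function of $(r_l)$ is a continuous function of the scalar
products of their rows, and is therefore a multiplier. For the element $b$ we
take $\one_Ea_0/|a_0|$.

\emph{3. The simplex.}
At each $x$, partition the colors into \emph{classes} by declaring $c,c'$
equivalent if $a_w^c=a_w^{c'}$ for all $w$. Elements of $\cA$ are constant on
classes. A \emph{vertex} is an element of $\cA$ of the form
\[
 b=\Pi\one_{\mathcal C}/|\mathcal C|,
\]
where $\mathcal C=\mathcal C_b(x)$ is a class. If the largest coordinates of
$a\in\cA$ form a single class at each $x$, then \eqref{eq:max} gives the
corresponding vertex. This applies to $a+ta_0$ for all but countably many
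$t$. Letting $t\downarrow0$ shows that every $a\in\cA$ has a vertex $b$ with
$b\cdot a=s(a)$.

Fix a bounded $a\in\cA$ and $\delta>0$. Starting from $z_0=a$, let
$z_{j+1}=z_j-\delta b_j$, where $b_j$ is a vertex with $b_j\cdot z_j=s(z_j)$.
A vector $z$ with coordinate sum zero satisfies $s(z)\ge|z|/D$, so
\[
 |z_{j+1}|^2\le|z_j|^2-2\delta|z_j|/D+\delta^2.
\]
Consequently, for all large $n$ and uniformly in $x$,
\begin{equation}\label{eq:greedy}
 \Bigl|a-\delta\sum_{j<n}b_j\Bigr|\le(D+1)\delta.
\end{equation}
In particular the vertices span a dense subspace of $\cA$. The case $a=0$
gives a sequence of vertices $(b_j^\circ)$ whose averages tend to zero
uniformly.

Let $b,b'$ be vertices and $\Omega=\{\mathcal C_b\ne\mathcal C_{b'}\}$. For
any vertex $z$, the largest coordinates of $z+4D(b-b')$ form the class
$\mathcal C_b$ on $\Omega$ and the class $\mathcal C_z$ off $\Omega$. So
$\one_\Omega b+\one_{\Omega^c}z\in\cA$, which means
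$\one_\Omega(z-b)\in\cA$. It follows that $\one_\Omega(z-b_j^\circ)\in\cA$
for every $j$. Averaging over $j$ gives $\one_\Omega z\in\cA$. Hence
$\one_\Omega$ is a multiplier.

Evaluating the averages of $(b_j^\circ)$ at a color in $\mathcal C_b$ gives
\[
 \frac{|\mathcal C_b|}D=\lim_{n\to\infty}\frac1n\sum_{j<n}
 \one\{\mathcal C_{b_j^\circ}=\mathcal C_b\}.
\]
Thus every function of $|\mathcal C_b|$ is a multiplier. This includes
$\one_E|b|^{-2}$, because $|b|^2=1/|\mathcal C_b|-1/D$, which is positive
exactly on $E$.

Finally, use \eqref{eq:greedy} to approximate the projected rows of all the
$r_l$ by combinations of finitely many vertices with constant coefficients.
Up to a common permutation of the colors, these approximations are determined
by the sizes of the classes involved and by which of the classes coincide. An
invariant function of the approximations is therefore a multiplier. Letting
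$\delta\downarrow0$ proves the same for every continuous invariant function
of $(r_l)$.
\end{proof}

\subsection{Passage to the limit}\label{sub:urn}
\begin{proof}[Proof of Theorem~\ref{thm:urn}]
At finite $N$, let $\Lambda_J$ be the conditional law of $(R_{lj})_{l\in J}$
given $\cG_J$, for $j\notin J$. Pass to a further subsequence along which the
array and all the $\Lambda_J$ converge jointly in law. The defining property
of $\Lambda_J$, tested against continuous functions, passes to the limit.

By exchangeability it suffices to prove \eqref{eq:urn} for
$I=\{1,\ldots,k\}$ and $J=\{1,\ldots,n\}$. Let $\widehat\Lambda_r$ be the
conditional law of $X(\sigma^{r+1})$ given $\cG_r$, and put
\[
 \eta=n\widehat\Lambda_n-k\widehat\Lambda_k-\sum_{k<j\le n}\delta_{X(\sigma^j)}.
\]
This measure has total mass zero. Subtracting the conclusions of
Lemma~\ref{lem:ibp} for $n$ and for $k$ shows that
$\int a_w\cdot a_{w'}\,d\eta\to0$ in $L^2$. Take a joint subsequential limit
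that includes $\theta$ and each term of $\eta$. If $x$ is sampled from any
one of these terms, then $(\theta,x)$ has the law of
$(\theta,X(\sigma^{k+1}))$. By Lemma~\ref{lem:large}, the limit of $\eta$ is
almost surely carried by points admissible for $\theta$. Lemma~\ref{lem:det}
gives \eqref{eq:urn} for all continuous invariant $\varphi$. It is therefore
an equality of measures on the compact orbit space, and it extends to Borel
functions.
\end{proof}

\section{Hierarchical geometry}\label{sec:geom}
Here we prove Theorem~\ref{thm:tree} and Corollary~\ref{cor:um}.
Section~\ref{sub:clone} duplicates replicas, and Section~\ref{sub:align} uses
the duplicates to align them. Define
\[
 \kappa(R)=\|R\|^2\quad\text{in the $O(D)$ case},\qquad
 \kappa(R)=\sum_{c,c'}e^{R^{cc'}}\quad\text{in the Potts case},
\]
and put $t_{ll'}=\kappa(R_{ll'})$. The function $\kappa$ is convex, and it is
unchanged by transposition and by multiplication by $\G$ on either side. For
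linear maps $Y,Y'$ from $\R^D$ to a Euclidean space,
\begin{equation}\label{eq:kernel}
 \kappa(Y\T Y)+\kappa(Y'{}\T Y')\le2\kappa(Y\T Y')
 \quad\Longrightarrow\quad Y'=Yg\text{ for some }g\in\G.
\end{equation}
In the $O(D)$ case the hypothesis says that $\|YY\T-Y'Y'{}\T\|^2\le0$. In the
Potts case, strict positive definiteness of the kernel $e^{y\cdot y'}$ shows
that $Y$ and $Y'$ have the same columns with the same multiplicities.

\subsection{Duplication}\label{sub:clone}
Let $J$ be finite with $|J|\ge2$. For $l\in J$, put
$t_l(J)=\max_{j\in J\setminus\{l\}}t_{lj}$. A label $l^*\notin J$ is a
\emph{clone of $l$} if, for some $g\in\G$,
\[
 R_{jl^*}=R_{jl}\,g\quad(j\in J\setminus\{l\}),\qquad t_{ll^*}\le t_l(J).
\]
Adding a clone to $J$ does not change $t_j(J)$ for any $j\in J$.

\begin{lemma}\label{lem:clone}
Almost surely, the conditional probability given $\cF_J$ that $l^*$ is a
clone of $l$ is positive.
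\end{lemma}
\begin{proof}
By \eqref{eq:urn} with $I=J\setminus\{l\}$, the measure $|J|\Lambda_J$ gives
mass at least one to the first condition. By \eqref{eq:urn} with $I=\{l\}$,
it gives mass $\Lambda_{\{l\}}(\kappa>t_l(J))$ to the failure of the second.
For $j\ne l$, the conditional law of $R_{lj}$ given $\cF_{\{l\}}$ is
$\Lambda_{\{l\}}$. Hence $\Lambda_{\{l\}}(\kappa\le t_{lj})>0$ almost surely,
and the second mass is less than one.
\end{proof}

By iteration, any prescribed finite sequence of clonings almost surely has
positive conditional probability given $\cF_J$. To prove an almost sure
property of $(R_{ll'})_{l,l'\in J}$, we may therefore assume that such an
extension exists and has all the almost sure properties already proved.

\subsection{Alignment and ordering}\label{sub:align}
\begin{lemma}\label{lem:closest}
Almost surely, whenever a pair $(l,l')$ maximizes $t$ among the pairs of
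distinct labels in a finite set $J$, there is $g\in\G$ such that
\[
 R_{ll'}=\sP(R_{ll'})\,g,\qquad
 R_{jl'}=R_{jl}\,g\quad(j\in J\setminus\{l,l'\}).
\]
\end{lemma}
\begin{proof}
Clone $l$ successively $n-1$ times, and then clone $l'$ successively $n-1$
times. The resulting block matrix is positive semidefinite, so
$R_{jj'}=W_j\T W_{j'}$ for linear maps $W_j$ from $\R^D$ to a Euclidean space.
Multiply the map of each clone on the right by the inverse of its element of
$\G$. This gives maps $Y_1=W_l,Y_2,\ldots,Y_n$ and
$Y'_1=W_{l'},Y'_2,\ldots,Y'_n$ with
\[
 Y_r\T Y'_{r'}=R_{ll'},\qquad W_j\T Y_r=R_{jl},\qquad W_j\T Y'_r=R_{jl'}
\]
for all $r,r'\le n$ and $j\in J\setminus\{l,l'\}$. For $r\ne r'$, both
$\kappa(Y_r\T Y_{r'})$ and $\kappa(Y'_r{}\T Y'_{r'})$ are at most $t_{ll'}$.

The averages $Y$ and $Y'$ of the two families satisfy the displayed
identities. By convexity, $\kappa(Y\T Y)$ and $\kappa(Y'{}\T Y')$ are at most
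$t_{ll'}+C/n$. Let $n\to\infty$ along a subsequence on which the Gram matrix
of $(Y,Y',(W_j))$ converges. The limit satisfies the hypothesis of
\eqref{eq:kernel}, so $Y'=Yg$. Then $R_{ll'}=Y\T Yg$, which gives
$\sP(R_{ll'})=Y\T Y$, and $R_{jl'}=W_j\T Yg=R_{jl}g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
\emph{1. Positive semidefiniteness.}
We choose $(g_j)_{j\in J}$ by induction on $|J|$, the case $|J|=1$ being
trivial. Take $(l,l')$ and $g$ from Lemma~\ref{lem:closest}, align
$J\setminus\{l'\}$, and set $g_{l'}=g\T g_l$. Then
$P_{ll'}=g_l\T\sP(R_{ll'})g_l$, and $P_{jl'}=P_{jl}$ for the remaining $j$.
So all the matrices are symmetric and positive semidefinite. Compactness of
$\G^{\mathbb N}$ gives one choice for all labels. For any such choice,
\begin{equation}\label{eq:polar}
 P_{jl}=g_j\T\,\sP(R_{jl})\,g_j,
\end{equation}
because both sides are positive semidefinite and have the same square.

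\emph{2. The tree.}
Suppose that $(l,l')$ maximizes $t$ in the triple $\{l,l',j\}$.
Lemma~\ref{lem:closest} gives $t_{jl}=t_{jl'}$ and
$\sP(R_{jl})=\sP(R_{jl'})$. Thus $t$ is ultrametric, and $P_{jl}=P_{jl'}$ by
\eqref{eq:polar}. In particular, if $t$ is constant on the pairs of a set of
labels, then so is $P$.

\emph{3. The ordering.}
Suppose $t_{12}\ge t_{13}=t_{23}$. By \eqref{eq:polar}, it remains to prove
$\sP(R_{13})\preceq\sP(R_{12})$. Starting from $J=\{1,2,3\}$, clone $1$ and
then $3$, each $n-1\ge1$ times. Let $J_1$ consist of $1$ and its clones, and
let $J_3$ consist of $3$ and its clones.

The definition of a clone and ultrametricity give $t=t_{12}$ on the pairs in
$J_1\cup\{2\}$. For each $l\in J_1$ they also give $t=t_{13}$ on the pairs in
$J_3\cup\{l\}$. Align the enlarged set. By Step~2, $P=P_{12}$ within $J_1$,
and $P=P_{13}$ both within $J_3$ and between $J_1$ and $J_3$. If $Y$ and $Y'$
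are the averages of the aligned maps over $J_1$ and $J_3$, then
\[
 0\preceq(Y-Y')\T(Y-Y')=P_{12}-P_{13}+O(1/n).
\]
By \eqref{eq:polar}, $\sP(R_{12})-\sP(R_{13})\succeq-(C/n)\,\mathrm{Id}$. Let
$n\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:um}]
If $P$ is positive semidefinite and $g$ is orthogonal, then
$\tr(Pg)\le\tr P$. So $q_{ll'}=\tr P_{ll'}$ in every limiting array, and the
singular values of $R_{ll'}$ are the eigenvalues of $P_{ll'}$. These
quantities are monotone for $\preceq$. The events in the statement are
therefore closed sets of probability zero under every limiting array.
\end{proof}

\section{Identification of the overlap law}\label{sec:law}
This section proves Theorem~\ref{thm:array}. Section~\ref{sub:ref} introduces
a reference model whose empirical spin distribution concentrates.
Section~\ref{sub:compare} shows that all models close to it in relative
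entropy have the same deterministic base measure in \eqref{eq:urn}.
Section~\ref{sub:finish} identifies the limit and proves convergence.

\subsection{A reference model}\label{sub:ref}
For $\epsilon\in[0,1]$, consider the Hamiltonian
\begin{equation}\label{eq:corrected}
 H_N(\sigma)+\sqrt\epsilon\,H_{N,p}(\sigma)-\frac N2\xi_\epsilon(R(\sigma,\sigma)),
 \qquad \xi_\epsilon(R)=\beta^2\|R\|^2+\epsilon\|R\|^{2p}.
\end{equation}
Let $G_N^\circ$ be its Gibbs measure at $\epsilon=0$.

We use the following form of the Parisi formula
\cite[Theorem~1.1 and the reformulation following it]{CM}. Let $\nu$ be a
compactly supported probability measure on $\R^D$, and let $H$ be a centered
Gaussian field with covariance $N\xi(R)$, where $\xi$ is convex. Then
\begin{equation}\label{eq:parisi}
 \lim_{N\to\infty}\frac1N\E\log\int e^{H(\sigma)-N\xi(R(\sigma,\sigma))/2}
 \,\nu^{\otimes N}(d\sigma)
 =\inf_{\mathsf q}\Bigl\{\E\log\int M_{\mathsf q}\,d\nu+c_\xi(\mathsf q)\Bigr\}.
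\end{equation}
The infimum is over bounded increasing paths of positive semidefinite
matrices. The random positive function $M_{\mathsf q}$ on $\R^D$ is the
cascade average of the exponential of the one-site field, and neither it nor
the number $c_\xi(\mathsf q)$ depends on $\nu$. The Gaussian part of
\eqref{eq:corrected} has covariance $N\xi_\epsilon(R)+O(1)$. By Gaussian
interpolation, the error changes the free energy by $O(1/N)$, so
\eqref{eq:parisi} applies.

The next argument is the one Chen \cite{ChenSelf} used for the self-overlap.

\begin{lemma}\label{lem:empirical}
For continuous $f:\Sigma\to\R$ and $\delta>0$, there is $c>0$ such that, for
all large $N$,
\[
 \E G_N^\circ\bigl(|\mu_\sigma(f)-P_1(f)|>\delta\bigr)\le e^{-cN}.
\]
\end{lemma}
\begin{proof}
Add $tN\mu_\sigma(f)$ to the Hamiltonian. Let $F_N(t)$ be the resulting
random free energy per site and $F(t)=\lim_N\E F_N(t)$. By
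\eqref{eq:parisi},
\[
 F(t)=\inf_{\mathsf q}\Bigl\{\E\log\int e^{tf}M_{\mathsf q}\,dP_1
 +c_{\xi_0}(\mathsf q)\Bigr\}.
\]
Each function in the infimum has second derivative at most $\|f\|_\infty^2$.
So $F(t)-\|f\|_\infty^2t^2/2$ is concave. Since $F$ is also convex, it is
differentiable. The law of each spin is $\G$-invariant and hence equals
$P_1$, so $F'(0)=\lim_N\E F_N'(0)=P_1(f)$. For $t>0$,
\[
 G_N^\circ\bigl(\mu_\sigma(f)>P_1(f)+\delta\bigr)
 \le\exp\bigl(N[F_N(t)-F_N(0)-tP_1(f)-t\delta]\bigr).
\]
Choose $t$ small and apply Gaussian concentration to $F_N(t)$ and $F_N(0)$.
Repeat with $-f$.
\end{proof}

\subsection{Comparison in relative entropy}\label{sub:compare}
\begin{lemma}\label{lem:compare}
Let $G_N'$ be the Gibbs measure of a Hamiltonian of the form
\eqref{eq:general}, and suppose $\E\KL(G_N'\Vert G_N^\circ)=o(N)$. Every
subsequence has a further subsequence and a deterministic measure $\lambda$
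such that, for both models, the law of $\sP(r)$ under $\Lambda_{\{1\}}(dr)$
converges in probability to $\lambda$.
\end{lemma}
\begin{proof}
Let $\mathbb P^\circ$ and $\mathbb P'$ be the laws of $(A,B,\sigma^1)$ in the
two models. Then $\KL(\mathbb P'\Vert\mathbb P^\circ)=o(N)$. By the
inequality
\[
 \mathbb P'(\mathcal E)\le
 \frac{\KL(\mathbb P'\Vert\mathbb P^\circ)+\log2}{\log(1/\mathbb P^\circ(\mathcal E))},
\]
events that are exponentially unlikely under $\mathbb P^\circ$ have vanishing
probability under $\mathbb P'$. In particular, Lemma~\ref{lem:empirical}
gives $\mu_{\sigma^1}\to P_1$ in probability in both models. By site
exchangeability, the same holds for the empirical measure on each block
$\cB_\ell$.

Take $k=1$ and let $\mathcal O(A,B,\sigma^1)$ be one of
\[
 m_w,\qquad v_w,\qquad a_w(\sigma^1)\cdot a_{w'}(\sigma^1),\qquad O_{w,w'}.
\]
We claim that $\mathcal O-c_N\to0$ in probability in both models, for the
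same deterministic sequence $c_N$.

The event $\|A\|_{\rm op}+\|B\|_{\rm op}\le10\sqrt N$ fails with
exponentially small probability. On this event each probe is a $C$-Lipschitz
function of $(A,B,\sigma^1)$ for the Euclidean norms. This follows by
induction from
\[
 N^{-1/2}|Aw-\widetilde A\widetilde w|
 \le10|w-\widetilde w|+\|A-\widetilde A\|\max_i|\widetilde w_i|.
\]
Hence $\mathcal O$ is $C/\sqrt N$-Lipschitz there. Let $\mathcal O^*$ be its
largest extension with the same Lipschitz constant. It is invariant under the
site permutations that preserve the finitely many blocks involved.

Put $\bar{\mathcal O}(\sigma)=\E^\circ[\mathcal O^*\mid\sigma^1=\sigma]$. By
\eqref{eq:posterior}, the event
$|\mathcal O^*-\bar{\mathcal O}(\sigma^1)|>\delta$ is exponentially unlikely
under $\mathbb P^\circ$. To compare two configurations, interpolate linearly
between $\Phi(\sigma)$ and $\Phi(\widetilde\sigma)$ in
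\eqref{eq:posterior}. The derivative of the mean of $\mathcal O^*$ is its
covariance with $\mathbf g\cdot(\Phi(\widetilde\sigma)-\Phi(\sigma))$. The
variance bound and $|\Phi(\sigma)-\Phi(\widetilde\sigma)|\le
C|\sigma-\widetilde\sigma|$ then give
\[
 |\bar{\mathcal O}(\sigma)-\bar{\mathcal O}(\widetilde\sigma)|
 \le C|\sigma-\widetilde\sigma|/\sqrt N.
\]
Choose deterministic configurations $\sigma_N^\circ$ whose empirical measures
converge to $P_1$ on each block involved and on the complement of their
union. In either model, some permutation preserving these sets brings
$\sigma^1$ within distance $o(\sqrt N)$ of $\sigma_N^\circ$, with probability
tending to one. The claim follows with
$c_N=\bar{\mathcal O}(\sigma_N^\circ)$.

Pass to a subsequence along which all the sequences $c_N$ converge and
$\widehat\Lambda_1$ converges in law in both models. Then $\theta$ has a
common deterministic limit. By Lemma~\ref{lem:ibp} with $n=1$, so does each
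$\widehat\Lambda_1(a_w\cdot a_{w'})$. Let $\widehat\Lambda$ and
$\widehat\Lambda'$ be independent realizations of the limit, each taken from
either model. By Lemma~\ref{lem:large}, with the larger of the two families
of constants $C_w$, Lemma~\ref{lem:det} applies to
$\widehat\Lambda-\widehat\Lambda'$. The two measures therefore give the same
law to the invariant function $\sP(r_1)$. By independence, this law is
deterministic and is the same in both models.
\end{proof}

\subsection{Completion of the proof}\label{sub:finish}
\begin{proof}[Proof of Theorem~\ref{thm:array}]
If $G_N'\propto e^{\Delta}G_N^\circ$, Jensen's inequality gives
\begin{equation}\label{eq:KL}
 \KL(G_N'\Vert G_N^\circ)\le G_N'(\Delta)-G_N^\circ(\Delta).
\end{equation}

\emph{1. The isotropy condition.}
Lemma~\ref{lem:empirical} gives \eqref{eq:iso} for $G_N^\circ$, with
exponentially small deviation probabilities. If $U(M)=-K\|M\|^2$ with
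$K\ge\beta^2/2$, we may take
\[
 \Delta=-(K-\beta^2/2)N\,\|R(\sigma,\sigma)-\mathrm{Id}/D\|^2\le0,
\]
because $\tr R(\sigma,\sigma)=1$. With probability tending to one,
$G_N^\circ(e^\Delta)\ge e^{-o(N)}$, so $G_N\le e^{o(N)}G_N^\circ$. Thus
\eqref{eq:iso} holds for $G_N$.

Now let $U$ be any function as in the theorem, and assume \eqref{eq:iso}.
Then $\Delta/N$ is a fixed continuous function of the self-overlap, and
\eqref{eq:KL} shows that $\E\KL(G_N\Vert G_N^\circ)=o(N)$. So
Lemma~\ref{lem:compare} applies.

\emph{2. The form of a limiting array.}
Work along a subsequence from Lemma~\ref{lem:compare} on which the array
converges. Then $\sP(R_{12})$ has law $\lambda$. By \eqref{eq:urn}, the joint
law of $(\sP(R_{12}),\sP(R_{13}))$ dominates $\frac12\lambda\otimes\lambda$.
These two matrices are comparable for $\preceq$, by Theorem~\ref{thm:tree}
and \eqref{eq:polar}. Hence any two points of the support of $\lambda$ are
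comparable.

The Gibbs measure is $\G$-invariant, so $\lambda$ is invariant under
conjugation by $\G$. If $P$ lies in its support, then $P$ and $gPg\T$ are
comparable and have the same trace, so they are equal. In the $O(D)$ case,
$P$ is therefore a multiple of the identity. In the Potts case, $P$ is a
linear combination of $\one\one\T$ and $\Pi$. There $P\one=\one/D$, by
Lemma~\ref{lem:closest} and because $R_{12}\one=R_{11}\one=\one/D$. In both
cases we obtain
\[
 P_{ll'}=mm\T+\frac{u_{ll'}}{\tr\Pi}\,\Pi,\qquad
 u_{ll'}=q_{ll'}-|m|^2\in[0,1].
\]
The array $u$ is ultrametric by Theorem~\ref{thm:tree}. It satisfies
\eqref{eq:gg} by \eqref{eq:urn}, with $\zeta$ the law of $u_{12}$. So it is
the RPC array with marginal $\zeta$.

For each $n$, the matrices $(R_{ll'})_{l\ne l'\le n}$ lie in the $\G^n$-orbit
determined by $(u_{ll'})_{l\ne l'\le n}$. Their law is invariant under
$\G^n$, and this action fixes $u$. A compact orbit carries a unique invariant
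probability measure. Hence the limiting array has the form \eqref{eq:limit}.

\emph{3. Uniqueness of $\zeta$.}
Fix $p\ge2$. Let $\mathcal P_{N,p}(\epsilon)$ be the expected free energy per
site of \eqref{eq:corrected}, and let $\chi_N(\epsilon)$ be
$\E\langle\|R_{12}\|^{2p}\rangle$ in that model. Gaussian integration by
parts gives
\[
 \mathcal P_{N,p}'(\epsilon)=-\tfrac12\chi_N(\epsilon)+O(1/N).
\]
For any sequence $\epsilon_N\to0$, the same calculation and \eqref{eq:KL}
bound the expected relative entropy of this model with respect to
$G_N^\circ$ by $C\epsilon_NN$. Lemma~\ref{lem:compare} then gives
$\chi_N(\epsilon_N)-\chi_N(0)\to0$. Since the sequence is arbitrary,
\[
 \omega(\epsilon):=\limsup_{N\to\infty}\ \sup_{\epsilon'\le\epsilon}
 |\chi_N(\epsilon')-\chi_N(0)|\longrightarrow0\qquad(\epsilon\downarrow0).
\]
By \eqref{eq:parisi}, $\mathcal P_{N,p}(\epsilon)$ converges to a limit
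$\mathcal P_p(\epsilon)$. Integrating the derivative over $[0,\epsilon]$
shows that every limit point of $\chi_N(0)$ lies within $\omega(\epsilon)$ of
$2(\mathcal P_p(0)-\mathcal P_p(\epsilon))/\epsilon$. Thus $\chi_N(0)$
converges. By Lemma~\ref{lem:compare}, every measure $\zeta$ arising in
Step~2 satisfies
\begin{equation}\label{eq:moments}
 \int\Bigl(|m|^4+\frac{u^2}{\tr\Pi}\Bigr)^p\zeta(du)
 =2\lim_{\epsilon\downarrow0}\frac{\mathcal P_p(0)-\mathcal P_p(\epsilon)}\epsilon,
 \qquad p\ge2.
\end{equation}
The moments of order at least two determine a probability measure on a
compact subset of $[0,\infty)$. Hence $\zeta$ depends neither on the
subsequence nor on $U$, and \eqref{eq:limit} holds along the full sequence.
\end{proof}

\end{document}
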